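# A dimension-free Komlós–Major–Tusnády theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple independent random vectors in a Hilbert space with Gaussian vectors so that the strong approximation inequality of Komlós, Major, Tusnády and Sakhanenko holds in every direction at once. The constants are absolute and the covariances are arbitrary. In $\mathbb R^d$ this gives the optimal dependence on $d$ for the Mallows (Wasserstein) distance between a random walk and a Gaussian walk, under exponential moments and under $p$ moments. It also gives a Gaussian approximation of the multivariate empirical distribution function with polylogarithmic error in every dimension.

## 1. Introduction

Let $X_1,X_2,\dots$ be independent centred random vectors with covariances $\Sigma_i$. A *Gaussian coupling* is a joint construction of this sequence and a sequence of independent vectors $G_i\sim N(0,\Sigma_i)$. Write
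$$D_k=\sum_{i\le k}(X_i-G_i),\qquad \Delta_n=\max_{k\le n}|D_k|.$$
The infimum of $\|D_n\|_p$ over couplings is the Mallows distance in the central limit theorem. The infimum of $\|\Delta_n\|_p$ is the Mallows distance between the whole paths.

### Known results

**One sum.** Johnson and Samworth [JS] studied the central limit theorem in Mallows distance. For i.i.d. real summands they conjectured the rate $\inf\|D_n\|_2=O(1)$. Rio [R] proved this under a fourth moment, and Bobkov [Bb] treated $p>2$. Multivariate bounds are in [Zh, EMZ, Bn], and dimension-free $L^2$ bounds were recently obtained in [FSWW, Ru].

**Paths in dimension one.** Komlós, Major and Tusnády [KMT] obtained $\Delta_n=O(\log n)$ for i.i.d. summands with an exponential moment. Sakhanenko [S1, S2] proved the sharp versions for non-identical summands, under exponential moments and under $p$ moments.

**Paths in $\mathbb R^d$.** Following Einmahl [E], Zaitsev obtained the rate $\log n$. For identity covariances and a Bernstein-type parameter $\tau\ge1$, his bound has order $\tau d^{23/4+\alpha}\log (2d)\log n$ for any $\alpha>0$ [Z, Theorem 2]. For non-identical covariances he needs consecutive blocks whose covariances are comparable to the identity [Z, Theorem 3], and he asks there whether this condition is necessary.

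For i.i.d. vectors with $p$ moments, Götze and Zaitsev proved
$$\|\Delta_n\|_p\le C_p\,A\,(\sigma_{\max}/\sigma_{\min})\,(n\mathbb E|X_1|^p)^{1/p}.$$
Here $A\ge d^{21/2}$, and $\sigma^2_{\max},\sigma^2_{\min}$ are the extreme eigenvalues of the covariance [GZ, Theorem 2].

**Empirical distribution functions on $\mathbb R^d$.** The unnormalised approximation error is polylogarithmic for $d=1$ [KMT], and for the uniform law in $d=2$ at a fixed sample size [T]. The case $d\ge3$ is listed as open in [C]. The best bound we know for it is $n^{1/3}$ times a power of $\log n$ [DMR].

### New results

Throughout, $c$ and $C$ are positive absolute constants unless stated otherwise. Our hypothesis is a vector form of Sakhanenko's condition:
$$\mathbb E\langle\theta,X_i\rangle^2e^{|X_i|/\tau}\le 3\,\mathbb E\langle\theta,X_i\rangle^2\qquad\text{for all }\theta\text{ and }i.\tag{S}$$
It holds whenever $|X_i|\le\tau$. In finite dimension, every law with an exponential moment satisfies it for some $\tau$. For a finite interval $I$ of indices, put $\sigma^2(I,\theta)=\sum_{i\in I}\mathbb E\langle\theta,X_i\rangle^2$.

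**Theorem 1.** *Let $(X_i)$ be a finite or infinite sequence of independent, centred, square-integrable vectors in a real separable Hilbert space, satisfying (S). There is one Gaussian coupling such that, for all $|\theta|\le1$, all intervals $I$, all $|\lambda|\le c$ and all $n$,*
$$\mathbb E\exp\Big(\frac\lambda\tau\sum_{i\in I}\langle\theta,X_i-G_i\rangle\Big)\le\Big(1+\frac{\sigma^2(I,\theta)}{\tau^2}\Big)^{C\lambda^2},\tag{1}$$
$$\mathbb E\exp\Big(\frac c\tau\max_{k\le n}|\langle\theta,D_k\rangle|\Big)\le 2+\frac{\sigma^2([1,n],\theta)}{\tau^2}.\tag{2}$$

**Corollary 2.** *Let $\Pi$ be any orthogonal projection of rank $d$, and let $B^2=\sum_{i\le n}\mathbb E|\Pi X_i|^2$. For all $p\ge1$, the same coupling satisfies*
$$\Big\|\max_{k\le n}|\Pi D_k|\Big\|_p\le C\tau\big(\sqrt{dq}+q\big),\qquad q=p+\log\Big(2+\frac{B^2}{d\tau^2}\Big).$$
*The order is optimal: for every $d$ and every $N=2^m\ge2$, there are $n=Nd$ independent centred vectors in the unit ball of $\mathbb R^d$ for which every Gaussian coupling has $\|\Delta_n\|_2\ge c(\sqrt{d\log N}+\log N)$.*

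**Corollary 3.** *Let $p\ge2$ and let $X_1,\dots,X_n$ be any independent centred vectors in $\mathbb R^d$ with finite $p$-th moments. There is a Gaussian coupling with*
$$\|\Delta_n\|_p\le Cp\;d^{1/2-1/p}\Big(\sum_{i\le n}\mathbb E|X_i|^p\Big)^{1/p}.$$
*The power of $d$ is optimal.*

**Corollary 4.** *Let $n\ge2$ and let $U_1,\dots,U_n$ be i.i.d. in $\mathbb R^d$ with an arbitrary distribution function $F$. They can be coupled with independent centred Gaussian processes $\mathbb B_i$ of covariance $F(t\wedge t')-F(t)F(t')$ so that, for all $x\ge0$,*
$$\mathbb P\Big(\max_{k\le n}\sup_t\Big|\sum_{i\le k}\big(1_{U_i\le t}-F(t)-\mathbb B_i(t)\big)\Big|>C_d(\log n)^d(\log n+x)\Big)\le e^{-x}.$$

To compare with [Z], recall the Bernstein class $\mathcal B_d(\tau)$ of centred laws satisfying
$$|\mathbb E\langle\theta,X\rangle^2\langle v,X\rangle^{m-2}|\le\tfrac12m!\,(\tau|v|)^{m-2}\,\mathbb E\langle\theta,X\rangle^2\qquad(m\ge3).$$
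Taking $v$ to be a coordinate vector and using Minkowski's inequality gives (S) with parameter $C\tau\sqrt d$. So for this class the answer to Zaitsev's question is that no covariance condition is needed. The laws in [Z, Theorem 2] belong to $\mathcal B_d(C\tau)$ (see [Z, §3]), and for them Corollary 2 gives the order $\tau(d\sqrt{\log n}+\sqrt d\log n)$.

### Method

We replace the dyadic scheme by the resolvent of a triangular Gram operator (§3). With it we couple Gaussian walks that have random covariances (§4). We also couple walks that have a Gaussian component and zero third moments (§5). Random signs are then handled using the Marcus–Spielman–Srivastava theorem and hypercontractivity (§6). A doubling map, which contracts the coupling error, gives the general case (§7).

Several ideas have precedents. Doubling underlies [JS]. Replacing summands in stages while matching third moments goes back to [S1, E] and to Zaitsev. Bounding a transport cost by a conditional-expectation velocity field follows [LNP, Bn]. The recursion in Lemma 6 is a linear relative of the self-balancing walk of [ALS].

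## 2. Tools

For $\ell\ge0$ and a real random variable $Z$, define
$$[Z]_\ell=\inf\{K>0:\ \mathbb Ee^{\lambda Z/K}\le e^{\lambda^2\ell}\text{ for all }|\lambda|\le1\}.$$
The following facts come from convexity, Taylor expansion and Jensen's inequality.

* **(N1)** $[\cdot]_\ell$ satisfies the triangle inequality and decreases in $\ell$. For $b\ge1$, $[Z]_\ell\le\sqrt b\,[Z]_{b\ell}$.
* **(N2)** If $Z'$ is an independent copy of $Z$, then $[(Z+Z')/2]_\ell\le[Z]_\ell/\sqrt2$.
* **(N3)** If $\mathbb EZ=0$ and $\|Z\|_p\le Kp$ for all $p\ge2$, then $[Z]_1\le CK$. A centred Gaussian or a Rademacher sum of variance at most $\ell$ has $[Z]_\ell\le1$.
* **(N4)** Suppose $[Z]_\Lambda\le K$ conditionally on a $\sigma$-field for which $\Lambda$ is measurable. If $\mathbb Ee^\Lambda\le e^\ell$, then $[Z]_\ell\le K$.

We compose couplings by the gluing lemma without further comment. Besides standard moment inequalities, we use four cited results.

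* **Partition** [MSS, Corollary 1.5]. If $\sum w_iw_i^\top\preceq \mathrm{Id}$ and $|w_i|^2\le\varepsilon$, the indices split into two sets, on each of which $\|\sum w_iw_i^\top\|_{\rm op}\le(2^{-1/2}+\sqrt\varepsilon)^2$. (The case of sum equal to $\mathrm{Id}$ implies this one, by adding short vectors.)
* **Hypercontractivity** [N]. If $\alpha,\beta$ are independent standard Gaussian vectors, then $\|\mathbb E_\beta\phi((\alpha+\beta)/\sqrt2)\|_3\le\|\phi(\alpha)\|_2$.
* **Gaussian Poincaré inequality** [P]. For standard Gaussian $g$, locally Lipschitz $f$ and $q\ge2$, $\|f(g)-\mathbb Ef(g)\|_q\le C\sqrt q\,\|\nabla f(g)\|_q$.
* **Superposition** [AGS, Theorem 8.2.1]. Let $(\mu_u)_{0\le u\le1}$ be a weakly continuous curve of probability measures on a Euclidean space. Suppose $\partial_u\mu_u+\operatorname{div}(\mathbf v_u\mu_u)=0$ and $\int_0^1\!\int|\mathbf v_u|^2d\mu_u\,du<\infty$. Then there is a random absolutely continuous path with marginals $\mu_u$ that solves $\dot y_u=\mathbf v_u(y_u)$.

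**Lemma 5.** *Let $\Theta_0\succeq\delta\,\mathrm{Id}$ and $\Theta_1=\Theta_0+B+B^\top\succeq0$. There are jointly Gaussian $\gamma_j\sim N(0,\Theta_j)$, $j=0,1$, with $\operatorname{Var}\langle a,\gamma_1-\gamma_0\rangle\le4\delta^{-1}|B^\top a|^2$ for all $a$.*

*Proof.* The vector $\gamma_0+B\Theta_0^{-1}\gamma_0$ has covariance $\Theta_1+B\Theta_0^{-1}B^\top$. So it can be written as $\gamma_1+\zeta$, with everything jointly Gaussian and $\zeta\sim N(0,B\Theta_0^{-1}B^\top)$. Then $\gamma_1-\gamma_0=B\Theta_0^{-1}\gamma_0-\zeta$, and both terms have covariance at most $\delta^{-1}BB^\top$. ∎

## 3. The resolvent

Let $E=E_1\oplus\dots\oplus E_n$ be an orthogonal sum of Euclidean spaces, and let $V_i:E_i\to\mathbb R^d$ be linear. A *test* is a vector
$$a=(1_{i\in I}V_i^\top\theta)_i\in E,$$
where $I$ is an interval and $|\theta|\le1$. Thus $\langle a,x\rangle=\langle\theta,\sum_{i\in I}V_ix_i\rangle$. The restriction of a test to a subsequence is a test for that subsequence.

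For $y\in E$, let $|y|_*$ be the least $b$ such that $|\langle y_i,x\rangle|\le b|V_ix|$ for all $i$ and all $x\in E_i$.

Let $L$ be the block lower triangular operator with $L_{ij}=V_i^\top V_j$ for $j<i$ and $L_{ii}=\frac12V_i^\top V_i$. Then $\langle Lx,x\rangle=\frac12|\sum V_ix_i|^2\ge0$. For $u\ge0$, put
$$R_u=(\mathrm{Id}+uL)^{-1},\qquad M_u=\mathrm{Id}-R_u=uLR_u.$$
These operators commute. With a dot denoting $d/du$,
$$u\dot M_u=M_uR_u,\qquad R_uM_w=\tfrac wuM_uR_w.\tag{3}$$

**Lemma 6.** *For $u>0$, $y\in E$ and every test $a$:*

1. *$R_u$ and $M_u$ are contractions, and $\int_0^\infty|M_u^\top R_u^\top y|^2\frac{du}u\le\frac12|y|^2$.*
2. *$|R_u^\top a|\le2/\sqrt u$ and $|R_u^\top a|_*\le2$.*
3. *$|M_ux|\le\sqrt u\,|V_ix|$ for $x\in E_i$. Equivalently, $|M_u^\top y|_*\le\sqrt u\,|y|$.*

*Proof.* Transposing $L$ amounts to reversing the order of the indices. So we may prove parts 1 and 2 without transposes.

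*Part 1.* We have $\langle M_ux,R_ux\rangle=u\langle LR_ux,R_ux\rangle\ge0$. Hence $|M_ux|^2+|R_ux|^2\le|x|^2$ and $\langle M_ux,x\rangle\ge|M_ux|^2$. Therefore
$$-u\tfrac d{du}|R_uy|^2=2\langle M_uR_uy,R_uy\rangle\ge2|M_uR_uy|^2,$$
and we integrate.

*Part 2.* First let $I=[k,n]$ and $y=R_ua$. Then $y_i=0$ for $i<k$. Put $s_i=\theta-u\sum_{j\le i}V_jy_j$. For $i\ge k$, the equation $y+uLy=a$ says that $y_i=V_i^\top(s_{i-1}+s_i)/2$. Consequently
$$|s_{i-1}|^2-|s_i|^2=\langle uV_iy_i,s_{i-1}+s_i\rangle=2u|y_i|^2.$$
So $|s_i|\le1$, $|y|_*\le1$ and $|y|^2\le1/(2u)$. Every test is a difference of two such suffix tests.

*Part 3.* For $x\in E_i$, the vector $Lx$ is $|V_ix|$ times the average of two suffix tests. Hence $|M_ux|=u|R_uLx|\le u|V_ix|/\sqrt{2u}$. ∎

By the *scalar setting* for vectors $v_i\in\mathbb R^d$ we mean $E_i=\mathbb R$ and $V_ix=xv_i$. If all $|v_i|\le1$, then $|y|_\infty\le|y|_*$.

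## 4. Gaussian walks with random covariances

**Proposition 7.** *Let $T_1,\dots,T_n$ be independent random positive semidefinite matrices with $\operatorname{tr}T_i\le1$. There is a pair $(\Gamma,G)$ such that, given $T=(T_i)$, we have $\Gamma\sim N(0,\bigoplus T_i)$ and $G\sim N(0,\bigoplus\mathbb ET_i)$, and*
$$\Big[\sum_{i\in I}\langle\theta,\Gamma_i-G_i\rangle\Big]_{\log(1+\sigma^2)}\le C,\qquad\sigma^2=\sum_{i\in I}\langle\theta,\mathbb ET_i\,\theta\rangle,$$
*for all intervals $I$ and all $|\theta|\le1$. In particular, $G$ is independent of $T$.*

*Proof.* **Step 1: a deterministic decomposition.** Work in the scalar setting for fixed vectors of norm at most one. For $H=\operatorname{diag}(h)$ and $P_u=M_u^2$, set
$$B=\int_0^1(\mathrm{Id}-P_u)H\dot P_u^\top du+\tfrac12(\mathrm{Id}-P_1)H(\mathrm{Id}-P_1)^\top.$$
Differentiating $(\mathrm{Id}-P_u)H(\mathrm{Id}-P_u)^\top$ shows that $B+B^\top=H$.

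Fix a test $a$, and let $b_u=(\mathrm{Id}-P_u)^\top a=(\mathrm{Id}+M_u^\top)R_u^\top a$. By Lemma 6,
$$|b_u|\le4\min(|a|,u^{-1/2}),\qquad|b_u|_\infty\le4.$$
With $\circ$ denoting the coordinatewise product,
$$B^\top a=Ah+\tfrac12(\mathrm{Id}-P_1)(h\circ b_1),\qquad Ah:=2\int_0^1M_uR_uM_u(h\circ b_u)\frac{du}u.\tag{4}$$
Lemma 6(1) and duality give
$$|Ah|^2\le2\int_0^1|M_u(h\circ b_u)|^2\frac{du}u.\tag{5}$$
Sum (5) over coordinate vectors $h$ and use Lemma 6(3). This gives
$$\|A\|_{\rm HS}^2\le2\int_0^1|b_u|^2du\le C\log(1+|a|^2).$$

We also have $\|A\|_{\rm op}\le C$. Indeed, for $u\le w$ and any vectors $z_u,z_w$,
$$|\langle b_u\circ M_u^\top z_u,\ b_w\circ M_w^\top z_w\rangle|\le|b_u|_\infty|M_u^\top z_u|_\infty|b_w||z_w|\le16\sqrt{u/w}\,|z_u||z_w|.$$
Schur's test then gives $|\int_0^1b_u\circ M_u^\top z_u\frac{du}u|^2\le C\int_0^1|z_u|^2\frac{du}u$. By duality, the right side of (5) is at most $C|h|^2$.

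Now suppose there are $2n$ vectors and $h=(\eta_1,-\eta_1,\dots,\eta_n,-\eta_n)$, where the $\eta_i$ are independent uniform signs. Write $Ah=A'\eta$. Both norms of $A'$ are at most $\sqrt2$ times those of $A$. For standard Gaussian $g$ and small $c$,
$$\mathbb Ee^{c|A'\eta|^2}=\mathbb Ee^{\sqrt{2c}\langle\eta,A'^\top g\rangle}\le\mathbb Ee^{c|A'^\top g|^2}\le e^{2c\|A'\|_{\rm HS}^2}.$$
The boundary term in (4) has squared norm at most $C\log(1+|a|^2)$. So, after decreasing $c$,
$$\mathbb E_\eta\, e^{c|B^\top a|^2}\le1+|a|^2.\tag{6}$$

**Step 2: symmetrisation.** By the spectral decomposition, there are independent pairs $(T_i,v_i)$ with $|v_i|\le1$ and $\mathbb E[v_iv_i^\top\mid T_i]=T_i$. We realise them as follows. Take independent copies $w_i^+,w_i^-$ of $v_i$ and independent signs $\eta_i$. Set $v_i=w_i^{\eta_i}$ and $v_i'=w_i^{-\eta_i}$, and then sample $T$ from its conditional law given $v$. The sequence $v'$ is independent of $(v,T)$.

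Given $(w,\eta)$, apply Step 1 to $w_1^+,w_1^-,\dots,w_n^+,w_n^-$. Two uses of Lemma 5 give a jointly Gaussian coupling of $N(0,(\mathrm{Id}+H)/2)$ and $N(0,(\mathrm{Id}-H)/2)$. Its difference, paired with a test $a$, has variance $q_a\le8|B^\top a|^2$.

Apply the map $x\mapsto(x_i^+w_i^++x_i^-w_i^-)_i$ to both vectors. The resulting pair has a random covariance matrix $\mathbf C$ with diagonal blocks $\bigoplus v_iv_i^\top$ and $\bigoplus v_i'v_i'^\top$. For the test given by $(I,\theta)$ we have $\mathbb E|a|^2=2\sigma^2$. So (6) yields $\mathbb Ee^{cq_a}\le1+\sigma^2$, with a smaller $c$.

Given $T$, let $(\Gamma,G)$ be centred Gaussian with covariance $\mathbb E[\mathbf C\mid T]$. The diagonal blocks are the required ones. The conditional variance of $\sum_I\langle\theta,\Gamma_i-G_i\rangle$ is $\mathbb E[q_a\mid T]$. Jensen's inequality, (N1), (N3) and (N4) finish the proof. ∎

## 5. Summands with a Gaussian component

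When third moments vanish and a Gaussian component is present, the error does not grow with the length of the interval.

**Proposition 8.** *Let $0<\delta<1$ and let the $V_i$ be injective. Let $\xi_i\in E_i$ be independent, with $\mathbb E\xi_i=0$, $\mathbb E\xi_i^{\otimes3}=0$ and covariance $K_i\preceq(1-\delta)\mathrm{Id}$. Assume that*
$$\mathbb E(1+\langle y,\xi_i\rangle^2)e^{|V_i\xi_i|}\le1/\delta\qquad(y\in E_i,\ |y|\le1).$$
*Put $K=\bigoplus K_i$, and let $\gamma\sim N(0,\mathrm{Id}-K)$ be independent of $\xi$. Then $\xi+\gamma$ can be coupled with $g\sim N(0,\mathrm{Id})$ so that $[\langle a,\xi+\gamma-g\rangle]_1\le C_\delta$ for every test $a$.*

*Proof.* In this proof, constants depend on $\delta$. Taylor's formula gives $\mathbb Ee^{\langle y,\xi\rangle}\le e^{|y|^2/(2\delta)}$ when $|y|_*\le1$. Hence
$$\|\langle y,\xi\rangle\|_q\le C(\sqrt q\,|y|+q|y|_*)\qquad(y\in E,\ q\ge2).\tag{7}$$

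**Step 1: the coupling.** For $0\le u\le1$, let $\Theta_u=\mathrm{Id}-M_uKM_u^\top\succeq\delta\,\mathrm{Id}$. Take $\gamma_u\sim N(0,\Theta_u)$ independent of $\xi$, and put
$$Y_u=M_u\xi+\gamma_u,\qquad h=M_u^\top\Theta_u^{-1}\gamma_u.$$
Then $Y_0$ is standard Gaussian. The covariance $Q=M_u^\top\Theta_u^{-1}M_u$ of $h$ is nonsingular for $u>0$, because $L$ is invertible. By Lemma 6,
$$Q\preceq\delta^{-1}\mathrm{Id},\qquad|\langle x,Q_{ii}x'\rangle|\le\delta^{-1}u\,|V_ix||V_ix'|\quad(x,x'\in E_i).\tag{8}$$
For smooth compactly supported $f$, Gaussian integration by parts gives
$$\tfrac d{du}\mathbb Ef(Y_u)=\mathbb E\langle\nabla f(Y_u),\dot M_u(\xi-Kh)\rangle.$$
Couple $g=Y_0$ with $Y_1$ by superposition, using the velocity field $\dot M_u\mathbb E[\xi-Kh\mid Y_u]$.

Next couple $Y_1$ with $\xi+\gamma$, keeping $\xi$ fixed and applying Lemma 5 to $\gamma$ and $\gamma_1$. The lemma applies because $\Theta_1-(\mathrm{Id}-K)=B+B^\top$ with $B=\frac12R_1K(\mathrm{Id}+M_1)^\top$.

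Let $D=\xi+\gamma-g$ and $W_u(y)=\mathbb E[\langle y,\xi-Kh\rangle\mid Y_u]$. By (3), (7) and Minkowski's inequality, for every $b\in E$ and $p\ge2$,
$$\|\langle b,D\rangle\|_p\le C\big(\sqrt p\,|R_1^\top b|+p|R_1^\top b|_*\big)+\int_0^1\|W_u(M_u^\top R_u^\top b)\|_p\frac{du}u.\tag{9}$$
By (7) and (8),
$$\|W_u(y)\|_q\le C(\sqrt q\,|y|+q|y|_*).\tag{10}$$
In Steps 3 and 4 we prove a better bound for small $u$:
$$\|W_u(y)\|_p\le Cp^{3/2}u^{1/2}\qquad\text{if }\ 2\le p\le\tfrac1{2u},\ \ |y|\le\tfrac2{\sqrt u},\ \ |y|_*\le2.\tag{11}$$

**Step 2: (11) implies the proposition.** Fix a test $a$ and $p\ge2$. Put $w=1/(2p)$, and split $a=R_w^\top a+b$ with $b=M_w^\top a$. The marginal laws alone give $\|\langle R_w^\top a,D\rangle\|_p\le Cp$, by (7) and Lemma 6(2).

We apply (9) to $b$. For $u\ge w$, (3) gives $R_u^\top b=\frac wuM_u^\top R_w^\top a$. So both $y=R_u^\top b$ and $y=M_u^\top R_u^\top b$ satisfy
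$$|y|\le2\sqrt w/u,\qquad|y|_*\le2\sqrt{w/u}.$$
Thus the first term of (9) is at most $Cp$. By (10), the integral over $[w,1]$ is at most $Cp\int_w^1\sqrt{w/u}\,\frac{du}u\le Cp$.

For $u\le w$, the vector $y=M_u^\top M_w^\top R_u^\top a$ satisfies the hypotheses of (11). So the integral over $[0,w]$ is at most $Cp^{3/2}\sqrt w\le Cp$. Hence $\|\langle a,D\rangle\|_p\le Cp$, and (N3) applies.

**Step 3: one summand.** Fix $u\le1/4$. For a function $\Psi(\xi_i,h_i)$ that is Lipschitz in $h_i$, put
$$\mathcal N_q(\Psi)=\|\Psi\|_q+\|\mathbb E_\xi\nabla_{h_i}\Psi\|_q,$$
where $\mathbb E_\xi$ integrates over $\xi$ only. We construct such functions $\Psi_i$ and $\rho_i$ with
$$\mathbb E[\langle y_i,\xi_i-K_ih_i\rangle\mid Y_u]=\mathbb E[\Psi_i+\rho_i\mid Y_u],\tag{12}$$
$$\mathcal N_q(\Psi_i)\le Cuq\,|y_i|\quad(2\le q\le1/u),\qquad\mathcal N_2(\rho_i)\le Ce^{-c/u}|y_i|.\tag{13}$$

By homogeneity we may take $|y_i|=1$. Write $\mu$ for the law of $\xi_i$, and put $|x|_V=|V_ix|$ and $F(x)=\langle y_i,x\rangle$. Since $K_i\preceq\mathrm{Id}$, every scalar function $\phi$ satisfies
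$$\Big|\int x\,\phi(x)\,d\mu\Big|\le\|\phi\|_{L^2(\mu)}.\tag{14}$$

The vector $z=h_i+Q_{ii}\xi_i$ is measurable with respect to $\mathcal F=\sigma(Y_u,\xi_j:j\ne i)$, because $h=M_u^\top\Theta_u^{-1}Y_u-Q\xi$. By Bayes' formula, the law of $\xi_i$ given $\mathcal F$ is proportional to $e^{\langle x,z\rangle-\langle x,Q_{ii}x\rangle/2}\mu(dx)$.

We truncate this likelihood. Let $t=t(x,z)=\langle x,z\rangle/|x|_V$, with $t(0,z)=0$, and define
$$\chi=e^{-|x|_V(t-1/8)_+},\qquad\Lambda=\chi\,e^{\langle x,z\rangle-\langle x,Q_{ii}x\rangle/2},\qquad\Lambda'=\Lambda1_{t\le1/8}.$$
Then $0\le\Lambda'\le\Lambda\le e^{|x|_V/8}$, and $\nabla_z\Lambda=x\Lambda'$ almost everywhere. Put
$$f_0(z)=\int\Lambda\,d\mu,\qquad f_1(z)=\int F\Lambda\,d\mu,\qquad\bar f_0=\max(f_0,\tfrac12),\qquad m=f_1/\bar f_0.$$
The formula for the conditional law shows that $\mathbb E[\chi(\xi_i,z)(F(\xi_i)f_0-f_1)\mid\mathcal F]=0$. Dividing by $\bar f_0$, we obtain (12) with
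$$\Psi_i=m(z)-\langle K_iy_i,z\rangle+\langle K_iy_i,Q_{ii}\xi_i\rangle,$$
$$\rho_i=F(\xi_i)\big(1-\chi f_0/\bar f_0\big)-(1-\chi)m,\qquad\chi=\chi(\xi_i,z).$$

*The bound on $\Psi_i$.* By (14), the functions $f_0,f_1,m$ and their gradients are bounded by $C$. Treating $|t|\le1/8$ by Taylor's formula and $|t|>1/8$ directly, we get
$$|\Lambda-1-\langle x,z\rangle|+|\Lambda'-1-\langle x,z\rangle|\le C(t^2+u)e^{|x|_V/4}.$$
Define $\omega(z)\ge0$ by
$$\omega(z)^2=\int(1+F^2)(t^2+u)^2e^{|x|_V/2}d\mu.$$
The first and third moments of $\mu$ vanish. So Cauchy–Schwarz and (14) give
$$|f_0-1|+|f_1-\langle K_iy_i,z\rangle|+|\nabla f_1-K_iy_i|\le C\omega.$$

Also $f_1=\int F(\Lambda-1)d\mu$, $\nabla f_0=\int x(\Lambda'-1)d\mu$ and $\int\langle x,z\rangle^2d\mu\le C\omega$. Hence
$$|f_1|+|\nabla f_0|\le C\min(1,\sqrt\omega+\omega)\le C\sqrt\omega.$$
The quotient rule now gives
$$|m-\langle K_iy_i,z\rangle|+|\nabla m-K_iy_i|\le C\omega.$$

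By (8), for each fixed $x$, the variable $t(x,z)$ is a centred Gaussian of variance at most $Cu$ plus a term bounded by $Cu|\xi_i|_V$. The same holds for $t(\xi_i,z)$ conditionally on $\xi_i$. By Minkowski's inequality,
$$\|\omega(z)\|_q+\|t(\xi_i,z)^2\|_q\le C(uq+u^2q^2)\le Cuq\qquad(2\le q\le1/u).\tag{15}$$
Finally, $|K_iy_i|_V\le\mathbb E|F(\xi_i)||\xi_i|_V\le C$. So the last term of $\Psi_i$ is at most $Cu|\xi_i|_V$ in absolute value, and it does not depend on $h_i$. This proves the first bound in (13).

*The bound on $\rho_i$.* Both $\rho_i$ and, almost surely, its gradient vanish outside the event
$$\mathcal B=\{t(\xi_i,z)>1/8\}\cup\{f_0(z)<1/2\}.$$
Since $\nabla_z\chi=-x\chi1_{t>1/8}$, we can write $\nabla\rho_i=\alpha\xi_i+\beta$, with $\alpha$ scalar and
$$|\rho_i|+|\alpha|+|\beta|\le C(1+|F(\xi_i)|)1_{\mathcal B}.$$
By (14), $\mathcal N_2(\rho_i)^2\le C\,\mathbb E(1+F(\xi_i)^2)1_{\mathcal B}$.

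On $\mathcal B$ we have $t(\xi_i,z)^2+\omega(z)\ge c$. The bound (15) also holds under the measure $(1+F(\xi_i)^2)\,d\mathbb P$. Indeed, this measure has mass at most $2$, keeps $h$ independent of $\xi_i$, and gives $e^{|\xi_i|_V}$ a bounded integral. Markov's inequality with $q=c'/u$ now proves the second bound in (13). If $c'/u<2$, that bound is trivial.

**Step 4: summation.** For any functions $\Phi_i(\xi_i,h_i)$ as above and $q\ge2$,
$$\Big\|\sum_i(\Phi_i-\mathbb E\Phi_i)\Big\|_q\le C\sqrt q\Big(\sum_i\mathcal N_q(\Phi_i)^2\Big)^{1/2}.\tag{16}$$
To see this, apply symmetrisation and Khintchine's inequality to $\sum(\Phi_i-\mathbb E_\xi\Phi_i)$, conditionally on $h$. Apply the Gaussian Poincaré inequality to $\sum\mathbb E_\xi\Phi_i$, using $Q\preceq\delta^{-1}\mathrm{Id}$. In both cases finish with the triangle inequality in $L^{q/2}$.

Since $W_u(y)$ is centred, (12) gives $W_u(y)=W'+W''$, where
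$$W'=\mathbb E\Big[\sum(\Psi_i-\mathbb E\Psi_i)\,\Big|\,Y_u\Big],\qquad W''=\mathbb E\Big[\sum(\rho_i-\mathbb E\rho_i)\,\Big|\,Y_u\Big].$$
Under the hypotheses of (11), the bounds (13) and (16) give
$$\|W'\|_{2p}\le Cp^{3/2}u^{1/2},\qquad\|W''\|_2\le Cu^{-1/2}e^{-c/u}.$$
Together with (10), the first of these gives $\|W''\|_{2p}\le C\sqrt{p/u}$. Interpolate between $L^2$ and $L^{2p}$, with weight $1/(p-1)$ on $L^2$:
$$\|W''\|_p\le C\sqrt{p/u}\;e^{-c/(up)}\le Cp^{3/2}u^{1/2}.$$
This proves (11). ∎

## 6. Random signs

**Proposition 9.** *In the scalar setting with $|v_i|\le1$, a uniform $\epsilon\in\{\pm1\}^n$ can be coupled with $g\sim N(0,\mathrm{Id})$ so that $[\langle a,\epsilon-g\rangle]_{\log(1+|a|^2)}\le C$ for every test $a$.*

*Proof.* We may discard the indices with $v_i=0$. Write $P_J$ for the coordinate projection onto $J\subset[1,n]$.

**Step 1: halving.** For a set $J$, let $R$ and $M$ be the operators of §3 for the subsequence $J$, at $u=10^{-3}$. Put $N_J=RR^\top$, extended by zero. By Lemma 6, $\langle a,N_Ja\rangle\le C$ for every test.

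Apply the partition theorem to the columns of $M$. It gives $J=J'\sqcup J''$ with $\|MP_{J'}\|_{\rm op}\le3/4$ and $\|MP_{J''}\|_{\rm op}\le3/4$. For $y\in\mathbb R^J$,
$$|y|\le|P_{J'}y|+|R^\top y|+|P_{J''}M^\top y|\le|P_{J'}y|+|R^\top y|+\tfrac34|y|.$$
Therefore
$$P_J\preceq32(P_{J'}+N_J),\qquad\text{and likewise with }J''.\tag{17}$$

Start with $J_0=[1,n]$. Partition $J_{j-1}$ in this way. Choose one of the two parts by a fair coin and call it $J_j$, and call the other $A_j$. Almost surely $J_j$ is eventually empty, so the $A_j$ partition $[1,n]$.

For a test $a$, put $s_j=|P_{J_j}a|^2$ and $\ell_j=\min(1,s_{j-1})$. Then
$$\mathbb E[1+s_j\mid J_0,\dots,J_{j-1}]=1+\tfrac12s_{j-1}\le(1+s_{j-1})e^{-\ell_j/4}.$$
So $(1+s_j)\exp(\frac14\sum_{i\le j}\ell_i)$ is a supermartingale, and
$$\mathbb E\exp\Big(\frac14\sum_j\ell_j\Big)\le1+|a|^2.\tag{18}$$
In Steps 2 and 3 we condition on all the sets.

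**Step 2: one stage.** Consider two random vectors supported on $A_j\cup A_{j+1}$:
$$(\gamma,\alpha/\sqrt2)\qquad\text{and}\qquad(\epsilon_{A_j},\alpha'/\sqrt2).$$
Here $\gamma$ is standard Gaussian on $A_j$, and $\alpha,\alpha'$ are standard Gaussian on $A_{j+1}$. Within each vector the two components are independent. We claim that the vectors can be coupled so that their difference $\mathcal E_j$ satisfies
$$[\langle a,\mathcal E_j\rangle]_{\ell_j}\le C\qquad\text{for every test }a.\tag{19}$$

Add independent $N(0,N_{J_{j-1}}+N_{J_j})$ noise to each vector. This costs at most $C$ in $[\langle a,\cdot\rangle]_1$. Applying (17) twice gives
$$\tfrac12P_{A_{j+1}}+N_{J_{j-1}}+N_{J_j}\succeq\kappa^2P_{A_j},\qquad\kappa^2=2^{-11}.$$
So the two noisy vectors have the laws of
$$\sqrt{1+\kappa^2}\,g_{A_j}+\Gamma\qquad\text{and}\qquad\epsilon_{A_j}+\kappa g'_{A_j}+\Gamma,$$
where $g,g'$ are standard Gaussian and $\Gamma$ is the same independent Gaussian vector in both.

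Keep $\Gamma$ fixed and apply Proposition 8 on $A_j$, with $\xi_i=\epsilon_i/\sqrt{1+\kappa^2}$ and an absolute $\delta$. Gluing gives $[\langle a,\mathcal E_j\rangle]_1\le C$. The marginal laws give $[\langle a,\mathcal E_j\rangle]_{s_{j-1}}\le2$, by (N3). This proves (19).

**Step 3: joining the stages.** Take independent standard Gaussian vectors $\alpha_j,\beta_j$ on $A_j$. Set $g_{A_j}=(\alpha_j+\beta_j)/\sqrt2$ and $\alpha_1'=\alpha_1$. At stage $j$, put
$$\gamma_j=(\alpha_j'+\beta_j)/\sqrt2.$$
Then sample $(\epsilon_{A_j},\alpha'_{j+1})$ from the coupling of Step 2, conditionally on its first vector being $(\gamma_j,\alpha_{j+1}/\sqrt2)$.

By induction, $(\gamma_j,\alpha_{j+1})$ is standard Gaussian and independent of the earlier signs. So $\epsilon$ is uniform, and each stage has the joint law of Step 2. The errors telescope: $g-\epsilon=\sum_j\mathcal E_j$.

Let $F_j=e^{\lambda\langle a,\mathcal E_j\rangle}$ and $\phi_j(\gamma_j)=\mathbb E[\prod_{i\ge j}F_i\mid\gamma_j]$. Later stages depend on stages $1,\dots,j$ only through $\gamma_{j+1}$. The vector $\beta_{j+1}$ is independent of stages $1,\dots,j$. Hence
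$$\phi_j(\gamma_j)=\mathbb E\Big[F_j\;\mathbb E_\beta\,\phi_{j+1}\Big(\frac{\alpha'_{j+1}+\beta}{\sqrt2}\Big)\;\Big|\;\gamma_j\Big].$$
Hölder's inequality and hypercontractivity give $\|\phi_j\|_2\le\|F_j\|_6\|\phi_{j+1}\|_2$. Therefore $\mathbb E\prod F_j\le\prod\|F_j\|_6$.

By (19), it follows that $[\langle a,g-\epsilon\rangle]_{\sum\ell_j}\le C$ conditionally on the sets. Now use (18), (N1) and (N4). ∎

The couplings that satisfy Proposition 9 with a fixed constant form a nonempty compact set. By lower semicontinuity, this set has a closed graph as a function of $(v_i)$. So the coupling can be chosen measurably in $(v_i)$.

## 7. Proof of Theorem 1

Take $\tau=1$. Until Step 3 we consider $n$ vectors in $\mathbb R^d$. For a coupling of two sequences $X,Y$, define its *cost* as
$$\sup_{I,\ |\theta|\le1}\Big[\sum_{i\in I}\langle\theta,X_i-Y_i\rangle\Big]_{\log(1+\sigma^2(I,\theta))},$$
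where $\sigma^2$ always refers to the original summands. Costs are subadditive under gluing. Inequality (1) says that some Gaussian coupling has cost at most $C$.

**Step 1: bounded summands.** Suppose $|X_i|\le1$. The independent coupling has finite cost. Indeed, its errors satisfy $[\,\cdot\,]_{\sigma^2}\le C$, and $\sigma^2\le(1+n)\log(1+\sigma^2)$.

Take a Gaussian coupling of cost $\kappa$, and two independent copies $(X,G)$ and $(X',G')$ of it. Put $v_i=(X_i-X_i')/2$. Then $|v_i|\le1$ and $\mathbb Ev_iv_i^\top=\Sigma_i/2$.

Given $v$, Proposition 9 couples $(\epsilon_iv_i)$ with $(g_iv_i)$. Proposition 7, with $T_i=v_iv_i^\top$, couples $(g_iv_i)$ with $G''\sim N(0,\bigoplus\Sigma_i/2)$. By (N4), the total cost is at most an absolute constant $C_0$.

These constructions depend on $(X,G,X',G')$ only through $v$. The conditional laws of $\epsilon$ and of $G''$ do not depend on $v$. So each of $\epsilon$ and $G''$ is independent of $(X,G,X',G')$. Define
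$$\tilde X_i=\frac{X_i+X_i'}2+\epsilon_iv_i,\qquad\tilde G_i=\frac{G_i+G_i'}2+G_i''.$$
The vector $\tilde X_i$ equals $X_i$ or $X_i'$ according to an independent coin, so $\tilde X$ has the law of $X$. Also $\tilde G$ has the law of $G$.

By (N2), the new coupling has cost at most $\kappa/\sqrt2+C_0$. After finitely many iterations the cost is at most $4C_0$.

**Step 2: condition (S).** Summing (S) over a basis and using Chebyshev's association inequality gives $\mathbb Ee^{|X_i|}\le3$. Fix a large absolute constant $r$, and define
$$z_i=\mathbb E[X_i\mid|X_i|\le r],\qquad Z_i=X_i1_{|X_i|>r}+z_i1_{|X_i|\le r}.$$
We have $z_i=-\mathbb E[X_i1_{|X_i|>r}]/\mathbb P(|X_i|\le r)$. So $|z_i|\le1$ and $\langle\theta,z_i\rangle^2\le Ce^{-r}\langle\theta,\Sigma_i\theta\rangle$. For $r$ large enough, (S) therefore gives
$$\mathbb E\langle\theta,Z_i\rangle^2e^{|Z_i|/2}\le\tfrac1{10}\langle\theta,\Sigma_i\theta\rangle,\qquad\mathbb E|Z_i|^3\le2,\qquad\mathbb Ee^{|Z_i|}\le3.\tag{20}$$

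Condition on the sequence $(X_i1_{|X_i|>r})$. The vectors $X_i-Z_i$ are then independent, centred and bounded by $2r$. Their conditional covariances $T_i$ are independent random matrices with $\mathbb ET_i=\Sigma_i-\operatorname{Cov}Z_i$.

Apply Step 1 conditionally and then Proposition 7, after rescaling by $2r$. By (N4), this couples $X$ with $Z+G^{(1)}$ at cost $C$. Here $G^{(1)}\sim N(0,\bigoplus(\Sigma_i-\operatorname{Cov}Z_i))$ is independent of $Z$.

We next cancel the third moments of $Z$. Let $\omega_i$ take values in the unit sphere or at $0$, with
$$\mathbb P(\omega_i\in A)=\tfrac12\mathbb E\big[|Z_i|^3;\ Z_i/|Z_i|\in A\big]$$
for Borel subsets $A$ of the sphere. This is possible by (20). Let $\beta_i$ equal $-2$ or $1$ with probabilities $1/3$ and $2/3$. Take all these variables independent, and put $U_i=\beta_i\omega_i$. Then $U_i$ is centred, $|U_i|\le2$, and
$$\mathbb EU_i^{\otimes3}=-\mathbb EZ_i^{\otimes3},\qquad\operatorname{Cov}U_i=\mathbb E|Z_i|Z_iZ_i^\top\preceq\Sigma_i/10.$$

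Split $G^{(1)}=G^{(2)}+G^{(3)}$ into independent Gaussian sequences with $\operatorname{Cov}G_i^{(2)}=\operatorname{Cov}U_i$. Step 1 couples $G^{(2)}$ with $U$. So $X$ is coupled at cost $C$ with $Z+U+G^{(3)}$, a sum of three independent sequences.

Finally, apply Proposition 8 with
$$E_i=\operatorname{range}\Sigma_i,\qquad V_i=\tfrac12\Sigma_i^{1/2},\qquad\xi_i=\Sigma_i^{-1/2}(Z_i+U_i).$$
By (20), its hypotheses hold with an absolute $\delta$. It couples $Z+U+G^{(3)}$ with $N(0,\bigoplus\Sigma_i)$, with errors satisfying $[\,\cdot\,]_1\le C$. The marginal laws give $[\,\cdot\,]_{\sigma^2}\le C$, by the exponential bound preceding (7). Since $\min(1,\sigma^2)\le2\log(1+\sigma^2)$, this last step also has cost at most $C$. This proves (1) in finite dimension.

**Step 3: passage to the limit.** Condition (S) is preserved by orthogonal projections. Couple the first $m$ coordinates of the first $m$ summands as above. Extend this to a coupling of the full sequences by gluing.

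The set of couplings of two fixed laws on a Polish space is weakly compact, so we can take a limit point as $m\to\infty$. By lower semicontinuity it satisfies (1) for finitely supported $\theta$. By Fatou's lemma it then satisfies (1) for all $|\theta|\le1$.

**Step 4: the maximum.** Fix $\theta$ and put $\sigma^2=\sigma^2([1,n],\theta)$. Group the times $0\le k\le n$ according to the integer part of $\sigma^2([1,k],\theta)$. There are at most $1+\sigma^2$ groups.

At the first time of each group, use (1). Within a group, each of the two projected walks gains variance less than $1$. By (S) and Doob's inequality, the maximal displacement of each walk within the group has an exponential moment bounded by $C$.

Hölder's inequality and a sum over the groups give $\mathbb E\exp(c\max_k|\langle\theta,D_k\rangle|)\le C(1+\sigma^2)^2$. Decreasing $c$ and using Jensen's inequality gives (2). ∎

## 8. Proofs of the corollaries

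### Corollary 2: upper bound

Let $\theta$ be uniform on the unit sphere of the range of $\Pi$. Writing a Gaussian vector in polar coordinates shows that
$$(\mathbb E_\theta|\langle\theta,y\rangle|^q)^{1/q}\ge c\sqrt{q/(q+d)}\;|\Pi y|.$$
By (2),
$$\mathbb E_\theta\,\mathbb E\max_k|\langle\theta,D_k\rangle|^q\le(C\tau q)^q\Big(2+\frac{B^2}{d\tau^2}\Big)\le(Ce\tau q)^q.$$
Hence $\|\max_k|\Pi D_k|\|_q\le C\tau\sqrt{q(q+d)}$. The bound follows because $p\le q$.

### Corollary 2: lower bound

Fix a centred real law on $[-1,1]$ with nonzero third moment. Consider any coupling of i.i.d. variables $\xi_1,\dots,\xi_N$ of this law with i.i.d. centred Gaussians $g_i$ of the same variance. Put $\delta_k=\sum_{i\le k}(\xi_i-g_i)$. We claim that
$$\frac1N\sum_{k\le N}\mathbb E\delta_k^2\ge c\log N.\tag{21}$$

For a dyadic interval $I$ of length $l\ge2$, let $h_I$ equal $-1$ on its left half, $1$ on its right half and $0$ elsewhere. Put $\psi(i)=\sum_{k\ge i}h_I(k)$. This is a nonnegative tent function, with $\sum\psi^2\le Cl^3$ and $\sum\psi^3\ge cl^4$.

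Let $a=\sum\psi(i)\xi_i$ and $b=\sum\psi(i)g_i$. Then $a-b=\langle h_I,\delta\rangle$, and
$$cl^4\le|\mathbb E(a^3-b^3)|\le\|a-b\|_2\,\|a^2+ab+b^2\|_2\le Cl^3\|a-b\|_2.$$
Thus $\mathbb E\langle h_I/\sqrt l,\delta\rangle^2\ge cl$. Bessel's inequality for the Haar system gives (21).

Now take $X_{(k-1)d+j}=\xi_{k,j}e_j$ for $k\le N$ and $j\le d$, with i.i.d. $\xi_{k,j}$. Summing (21) over the coordinates gives $\mathbb E\Delta_n^2\ge cd\log N$.

For the other term, divide the $N$ steps of the first coordinate into windows of length $l=\lceil c\log N\rceil$. Each Gaussian window sum exceeds $2l$ with probability at least $e^{-Cl}\ge c'N^{-1/2}$. So with probability bounded below, some window sum does. The corresponding sum of the $\xi$'s is at most $l$, and then $\Delta_n\ge l/2$. ∎

### Corollary 3

Normalise so that $\sum\mathbb E|X_i|^p=1$, and put $\tau_j=2^{-j}d^{-1/p}$. For $0\le j\le J$, let $X_i^{(j)}$ be the centred version of $X_i1_{\tau_{j+1}<|X_i|\le\tau_j}$. Let $X_i^{\rm rest}=X_i-\sum_jX_i^{(j)}$.

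The vectors $(X_i^{(j)}/\tau_j)_{j\le J}\in\mathbb R^{d(J+1)}$ have norm at most $2$, because the shells are disjoint. Apply Theorem 1 to them. Extend the coupling so that the vectors $((X_i^{(j)})_j,X_i^{\rm rest})$ are coupled with Gaussian vectors of the same covariances. Summing the components gives a Gaussian coupling of $(X_i)$.

On the $j$-th copy of $\mathbb R^d$,
$$B^2\le\sum_i\mathbb P(|X_i|>\tau_{j+1})\le2^{(j+1)p}d.$$
So Corollary 2 applies with $q\le Cp(j+1)$. Level $j$ contributes at most $C\tau_j\,p(j+1)\sqrt d$ to $\|\Delta_n\|_p$. These contributions sum to at most $Cp\,d^{1/2-1/p}$.

For $J$ large,
$$\sum\mathbb E|X_i^{\rm rest}|^2\le2\tau_0^{2-p}=2d^{1-2/p},\qquad\sum\mathbb E|X_i^{\rm rest}|^p\le2^p.$$
Rosenthal's inequality in Hilbert space [Pi, Theorem 4.1] bounds the $L^p$ norm of the maximal partial sum of independent centred $Y_i$ by $Cp\{(\sum\mathbb E|Y_i|^2)^{1/2}+(\sum\mathbb E|Y_i|^p)^{1/p}\}$. So the remainder contributes at most $Cp\,d^{1/2-1/p}$. Its Gaussian counterpart obeys the same bound, by Doob's inequality and Gaussian moment comparison.

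For optimality, take $n=d$ and $X_i=\epsilon_ie_i$. Every coupling has $\mathbb E|D_d|^2\ge cd$, while $\sum\mathbb E|X_i|^p=d$. ∎

### Corollary 4

By passing to a copula of $F$, we may assume that $U_i\in(0,1]^d$ has uniform marginals. We use a dyadic embedding, in the spirit of [DMR].

Let $m=\lceil\log_2n\rceil$. Let $\mathcal R$ be the set of products of half-open dyadic intervals of lengths $1,\frac12,\dots,2^{-m}$. Put
$$X_i=\big(1_{U_i\in R}-\mathbb P(U_i\in R)\big)_{R\in\mathcal R}.$$
Each point lies in $(m+1)^d$ of these boxes, so $|X_i|\le2(m+1)^{d/2}$.

For $t$ in the grid of mesh $2^{-m}$, the box $(0,t]$ is a disjoint union of at most $(m+1)^d$ members of $\mathcal R$. Hence
$$1_{U_i\le t}-F(t)=\langle\theta_t,X_i\rangle\qquad\text{with }|\theta_t|\le(m+1)^{d/2}.$$
Apply Theorem 1 and set $\mathbb B_i(t)=\langle\theta_t,G_i\rangle$ on the grid. Extend each $\mathbb B_i$ off the grid using its conditional law. Inequality (2) and a union bound over at most $(2n+1)^d$ points give the required estimate on the grid.

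It remains to bound the oscillations within grid cells. Rounding $t$ down to the grid changes $(0,t]$ only within $d$ grid slabs, each of probability at most $1/n$. The number of sample points in a slab has exponential moment at most $e^{e-1}$. A union bound over slabs bounds the empirical oscillation by $C_d(\log n+x)$, outside an event of probability $e^{-x}/3$.

For $k\le n$, the increments of $\sum_{i\le k}\mathbb B_i$ have variance at most $n|t-t'|_1$. The cells have side at most $1/n$. So Dudley's entropy bound shows that the oscillation on a cell has mean at most $C_d$. Gaussian concentration and a union bound over cells and over $k$ complete the proof. ∎
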